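\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand*{\Cat}{\mathcal{C}}
\newcommand*{\Hm}{\mathcal{H}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\Oq}{\mathcal{O}}
\newcommand*{\Um}{\mathcal{U}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\alc}{\mathbf{A}}
\newcommand*{\weights}{\mathbf{P}}
\newcommand*{\fg}{\mathfrak{g}}
\newcommand*{\fh}{\mathfrak{h}}
\newcommand*{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

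\begin{document}

\title{On the unitary dual of complex semisimple quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible unitary representations of the Drinfeld double of the $q$-deformation of any simply
connected compact semisimple Lie group $K$ in terms of classical data. They correspond to pairs consisting of a
conjugacy class in $K$ and an irreducible unitary representation, with real infinitesimal character, of the
complexified centraliser. The correspondence is constructed by deforming representations of the double of $K$
with twisted Knizhnik-Zamolodchikov equations, and it also determines the Fell topology.
\end{abstract}

\maketitle

\section{Introduction}

If $K$ is a simply connected compact semisimple Lie group and $0<q<1$, then the Drinfeld double $G_q$ of the
$q$-deformation $K_q$ is a locally compact quantum group which quantises the complexification $G$ of $K$, see
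\cite{PW}, \cite{VY}. A basic problem is to determine its unitary dual $\Irr(G_q)$. This is equivalent to
classifying the irreducible representations of the tube algebra of the representation category of $K_q$
\cite{GJ}, \cite{NY}. The spherical part of the problem asks for all central states on $K_q$, which govern
approximation and rigidity properties of the associated quantum groups and subfactors \cite{DFY}, \cite{PV}.

Pusz solved the problem for $K=SU(2)$ \cite{Pusz}. In general the simple admissible modules are known from work of
Joseph and Letzter, see \cite{VY}, and the difficulty is to decide which of them are unitarisable. Arano proved that
the answer is the same as for $G$ when the imaginary part of the continuous parameter is small, and deduced the
classification for $K=SU(n)$ as well as central property (T) in higher rank \cite{Arano1}, \cite{Arano2}. Outside
type $A$ this comparison misses a part of the dual, and to our knowledge the problem has remained open there.

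In this paper we treat all types and all parameters. Our construction bears some resemblance to the strategy by which Voigt proves the Baum-Connes
conjecture for $G_q$ in \cite{Voigt}, building on \cite{MV}. There one places $G_q$ in a family whose member at $q=1$ is
not $G$ but the double $G_1$ of the classical group $K$, solves the problem for $G_1$, and carries the solution back.
The group $C^*$-algebra of $G_1$ is the crossed product of $C(K)$ by the conjugation action, so its irreducible
representations are induced from the centralisers $L=Z_K(t)$ of elements $t\in K$. In \cite{Voigt} the way back is
provided by $KK$-theory, which does not detect positivity. We use instead the holonomy of a Knizhnik-Zamolodchikov
connection on the circle, twisted by $t$ and coupled to a representation of the complex group $L_\CC=Z_G(t)$.

The outcome is a Jordan decomposition
$$
\Irr(G_q)\;\cong\;\bigsqcup_{[t]}\,\Irr_\RR(Z_G(t)).
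$$
Here $[t]$ runs over the conjugacy classes of $K$, and $\Irr_\RR$ denotes the irreducible unitary representations with
real infinitesimal character. Moreover, $\Irr(G_q)$ is covered by finitely many open sets, each homeomorphic to an open
subset of the unitary dual of one of the groups $Z_G(t)$. The new representations come from centralisers which are not
Levi subgroups, and such centralisers exist in every type other than $A$. The answer is explicit whenever the
classical duals are, for instance for $Sp(n)$ and $G_2$. We do not add to the classical problem, which is the
summand $t=1$.

The shape of the result recalls the theorem of Barbasch and Moy for affine Hecke algebras \cite{BM}. The $r$-matrices
we use are variants of the trigonometric solutions of Belavin and Drinfeld \cite{BD}, and equations of this kind were
studied by Cherednik \cite{Cherednik} and Enriquez \cite{Enriquez}. Unitarity of Knizhnik-Zamolodchikov holonomies
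was exploited in \cite{NT} and \cite{DNTY}. Non-Levi centralisers appear algebraically in Mudrov's quantisation of
conjugacy classes \cite{Mudrov}.

The text is arranged as follows. Section \ref{secprelim} states the known results we rely on. In section \ref{seckz}
we construct functors from modules for the groups $Z_G(t)$ to modules for $G_q$. In section \ref{secsub} we show that
they create no new submodules if the infinitesimal character is real, and we compute central characters. The
classification and the description of the topology are given in section \ref{secdual}.

As for notation, $V_\mu$ is the $\mu$-weight space of a representation $V$, its character is $\chi_V$, and $\bar V$ is
its conjugate. We use leg numbering, and write $X^{(j)}$ for the action of $X$ on the $j$-th tensor factor.

\section{Preliminaries} \label{secprelim}

This section fixes our conventions for quantum groups and for classical Harish-Chandra modules.

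Let $T\subset K$ be a maximal torus, with Weyl group $W$ and weight lattice $\weights$, and let $\fh\subset\fg$ be the
complexified Lie algebras. Let $X\mapsto X^*$ be the antilinear map on $\fg$ which equals $-1$ on the Lie algebra of
$K$. We fix positive roots with half sum $\rho$, normalise the invariant form so that short roots have square length
$2$, and use it to identify $\fh$ with $\fh^*$. Write $\fh_\RR$ for the real span of $\weights$, and choose root vectors
with $(e_\alpha,e_{-\alpha})=1$. Let $\Omega\in\fg\otimes\fg$ be the Casimir tensor and $C$ the Casimir element. We put
$$
\hbar=\frac{\log q}{\pi i}\in i\RR,\qquad q^{2\lambda}=\exp(2\pi i\hbar\lambda)\in T_\CC\quad\text{for }\lambda\in\fh .
$$

For finite dimensional unitary representations $V_1,V_2,V_3$ of $K$ consider the equation
\begin{equation}\label{eqassoc}
\Psi'(z)=\hbar\Big(\frac{\Omega_{12}}{z}+\frac{\Omega_{23}}{z-1}\Big)\Psi(z)
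\end{equation}
on $(0,1)$. It has solutions $\Psi_0\sim z^{\hbar\Omega_{12}}$ near $0$ and $\Psi_1\sim(1-z)^{\hbar\Omega_{23}}$ near
$1$, and the Drinfeld associator is the unitary $\Phi=\Phi_{123}=\Psi_1^{-1}\Psi_0$. Let $\Cat$ be the category of finite
dimensional unitary representations of $K$, with associativity constraint
$\Phi:(V_1\otimes V_2)\otimes V_3\to V_1\otimes(V_2\otimes V_3)$ and braiding $b=\mathrm{flip}\circ q^{\Omega}$.
The following result is due to Drinfeld and Kazhdan-Lusztig. For its unitary form see Theorem 1.1 in \cite{NT}.

\begin{theorem}\label{DKL}
There is a unitary braided monoidal equivalence, preserving highest weights, between $\Cat$ and the category of finite
dimensional unitary representations of $K_q$.
\end{theorem}

We may therefore describe Yetter-Drinfeld modules over $K_q$ in terms of $\Cat$. By a $G_q$-module we mean an algebraic
direct sum $\X$ of objects of $\Cat$ with a half-braiding, that is, natural isomorphisms
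$c_U:\X\otimes U\to U\otimes\X$ such that $c_{U\otimes V}=(\id\otimes c_V)(c_U\otimes\id)$, with associators understood.
It is admissible if all $K$-multiplicities are finite, and unitarisable if all $c_U$ are unitary for some $K$-invariant
inner product. Taking $K_q$-finite vectors identifies $\Irr(G_q)$ with the set of isomorphism classes of simple
admissible unitarisable $G_q$-modules, see \cite{Arano1}, \cite{NY} and chapter 6 in \cite{VY}.

Put $M_U=b_{U,\X}\,c_U\in\End(\X\otimes U)$. For irreducible $U$ let $\xi_U\in U\otimes\bar U$ be an invariant unit
vector, and consider the partial quantum trace
\begin{equation}\label{eqzU}
z_U=\dim_q(U)\,(\id\otimes\xi_U^*)(M_U\otimes\id)(\id\otimes\xi_U)\in\End(\X).
\end{equation}
The operators $M_U$ identify $G_q$-modules with modules over the coend algebra $\Oq=\bigoplus_U U\otimes\bar U$ of
$\Cat$, in such a way that the quantum character of $U$ acts by $z_U$. This algebra is Majid's braided function algebra
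\cite{Majid}, or equivalently the locally finite part of $U_q(\fg)$. We need the separation of variables theorem of
Joseph and Letzter \cite{JL}, which holds whenever $q$ is not a root of unity, see chapter 3 in \cite{VY}.

\begin{theorem}\label{separation}
The invariants $\Oq^K$ form a central subalgebra of $\Oq$, which the quantum characters identify with $R(K)\otimes\CC$.
There is a subobject $\mathbb{H}\subset\Oq$ such that multiplication $\mathbb{H}\otimes\Oq^K\to\Oq$ is bijective, and
$\dim(\mathbb{H}\otimes V)^K=\dim V_0$ for all $V\in\Cat$.
\end{theorem}

We say that $\X$ has central character $s\in T_\CC$ if $z_U=\chi_U(s)$ for all $U$. Every simple admissible module has a
central character, unique up to $W$. Let $Q_s(V)$ be the largest quotient of the free module $\bar V\otimes\Oq$ with
central character $s$. For $\X$ with central character $s$ and $V'\in\Cat$ we then have
\begin{equation}\label{eqQ}
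\Hom_{G_q}(Q_s(V),\X)=(\X\otimes V)^K,\qquad \dim(Q_s(V)\otimes V')^K=\dim(\bar V\otimes V')_0 .
\end{equation}

Now let $L\subset K$ be a closed connected subgroup containing $T$, with complexified Lie algebra $\fl$, Casimir element
$C^L$ and half sum of positive roots $\rho_L$. For the following facts see \cite{Duflo1}, \cite{Knapp}.
A Harish-Chandra module for $L_\CC$ is a direct sum $\Hm$ of irreducible representations of $L$ with finite
multiplicities, together with two commuting representations $\pi_+,\pi_-$ of $\fl$ whose sum $\pi$ is the differential of
the action of $L$. We always assume that $\Hm$ has finite length, which is equivalent to finite generation.
A sesquilinear form is invariant if $\pi_\pm(X)^*=\pi_\mp(X^*)$, and we write $\Hm^h$ for the Hermitian dual.
The simple modules with an invariant inner product correspond to the elements of $\Irr(L_\CC)$.

If $\Hm$ is simple then $\pi_+$ and $\pi_-$ have infinitesimal characters $\lambda,\lambda'\in\fh$, which can be chosen
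such that $\lambda+\lambda'\in\weights$. We call $\lambda$ the left infinitesimal character. A module is called
\emph{real} if $\lambda\in\fh_\RR$, and hence $\lambda'\in\fh_\RR$, for all of its composition factors. The Hermitian dual
of a real module is real. For $\zeta$ in the centre of $\fl$ we write $\Hm[\zeta]$ for the module obtained by replacing
$\pi_\pm(X)$ with $\pi_\pm(X)\pm(\zeta,X)$. If $\zeta\in i\fh_\RR$ this is a twist by a unitary character.

Let $L'$ be the centraliser in $L$ of $\eta\in\fh_\RR$. Let $R(\eta)$ be the set of roots of $\fl$ with
$(\alpha,\eta)>0$, and let $2\rho(\eta)$ be their sum. Normalised parabolic induction of a module $\Hm'$ for $L'_\CC$
gives a module $\Ind(\Hm')$ for $L_\CC$. Evaluation at the identity is a map $\ell:\Ind(\Hm')\to\Hm'$ with
\begin{equation}\label{eqell}
\ell\pi_+(e_\alpha)=0=\ell\pi_-(e_{-\alpha}),\qquad \ell\pi_\pm(X)=\big(\pi'_\pm(X)\pm(\rho(\eta),X)\big)\ell
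\end{equation}
for $\alpha\in R(\eta)$ and $X\in\fl'$, and it induces isomorphisms
$(\Ind(\Hm')\otimes V)^L\cong(\Hm'\otimes V)^{L'}$. If $L'=T$ and $\Hm'=\CC_{\lambda,\mu}$ is the character with
$\pi'_+=\lambda$ and $\pi'_-=-\lambda-\mu$, where $\mu\in\weights$, we get the principal series module
$I_L(\lambda,\mu)$. It has left infinitesimal character $\lambda$, and $(I_L(\lambda,\mu)\otimes V)^L\cong V_\mu$.
For $\lambda$ outside a countable union of hyperplanes, the modules $I_L(\lambda,\mu)$ for $\mu\in\weights$ are simple
and pairwise nonisomorphic.

Finally, let $U(\fl)_\lambda$ be the largest quotient of $U(\fl)$ with infinitesimal character $\lambda$. We put
$\Um_\lambda(V)=U(\fl)_\lambda\otimes\bar V$, where $L$ acts diagonally and $\pi_+$ is left multiplication. This module is
generated by $1\otimes\bar V$, and it represents the functor $\Hm\mapsto(\Hm\otimes V)^L$ on modules with left
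infinitesimal character $\lambda$. By Kostant's separation theorem \cite{Kostant1} it can be realised on a representation
of $L$ independent of $\lambda$, with $\pi_\pm$ polynomial in $\lambda$, and
\begin{equation}\label{eqU}
\dim(\Um_\lambda(V)\otimes V')^L=\dim(\bar V\otimes V')_0 .
\end{equation}
For generic $\lambda$ the canonical map $\Um_\lambda(V)\to\bigoplus_\mu I_L(\lambda,\mu)\otimes V_\mu^*$ is surjective
by the previous paragraph, and hence bijective by \eqref{eqU}.

\section{Twisted Knizhnik-Zamolodchikov equations} \label{seckz}

In this section we construct $G_q$-modules from Harish-Chandra modules for centralisers. We first express
half-braidings in terms of multiplicity spaces, in the spirit of the annular picture in \cite{GJ}.

A direct sum $\X$ of objects of $\Cat$ is the same thing as a linear functor $E(V)=(\X\otimes V)^K$ from $\Cat$ to vector
spaces. Invariant inner products on $\X$ correspond to inner products on the spaces $E(V)$ with $E(\phi^*)=E(\phi)^*$.
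We write $\phi$ instead of $E(\phi)$, and suppress flips by leg numbering.

\begin{lemma}\label{rotation}
Half-braidings on $\X$ correspond bijectively to natural automorphisms $S=S_{U,V}$ of $E(U\otimes V)$ such that
\begin{equation}\label{eqhex}
S_{12,3}=\Phi_{312}\,S_{2,31}\,\Phi_{231}\,S_{1,23}\,\Phi_{123}
\end{equation}
on $E(V_1\otimes V_2\otimes V_3)$. The half-braiding is unitary if and only if all $S_{U,V}$ are, and $M_U$ acts on
$E(U\otimes V)$ by $q^{-C^{(1)}-\Omega}S_{U,V}$.
\end{lemma}

\begin{proof}
On $(U\otimes Y)^K$ we have $\Omega=-C_U$, so the flip $\tau_U:(U\otimes Y)^K\to(Y\otimes U)^K$ equals
$q^{C_U}b_{U,Y}$. The hexagon identities and $q^{C_{U\otimes V}}=b_{V,U}b_{U,V}\,q^{C_U+C_V}$ give
$\tau_{U\otimes V}=\tau_V\tau_U$, with associators understood. Given natural isomorphisms $c_U$ define
$$
\sigma_{U,V}=\tau_U(c_U\otimes\id):E(U\otimes V)\to E(V\otimes U).
$$
By the Yoneda lemma in the variable $V$, every natural isomorphism $\sigma$ arises from a unique $c$. Naturality of
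$\tau$ shows that $c$ is a half-braiding if and only if
$\sigma_{V_1\otimes V_2,V_3}=\sigma_{V_2,V_3\otimes V_1}\sigma_{V_1,V_2\otimes V_3}$. Writing
$\sigma=\mathrm{flip}\circ S$ and inserting associators turns this into \eqref{eqhex}. The remaining claims follow
since $\tau_U$ is unitary and equals $q^{C_U}b_{U,\X\otimes V}$.
\end{proof}

Let $\alc=\{x\in\fh_\RR\mid 0\le(\alpha,x)\le1\text{ for all }\alpha>0\}$ be the fundamental alcove. Since $K$ is simply
connected, the elements $t_x=\exp(-2\pi ix)$ for $x\in\alc$ represent each conjugacy class exactly once, and their
centralisers $L_x$ are connected. Fix $x$ and write $t=t_x$ and $L=L_x$.

For $0\le a<1$ let $\Omega_a$ be the part of $\Omega$ whose first leg lies in the $e^{-2\pi ia}$-eigenspace of $\Ad(t)$.
Thus $\Omega_0=\sum_kX_k\otimes X_k$ for an orthonormal basis of $\fl$ with $X_k^*=X_k$. Define
$$
r(u)=\tfrac12\cot(u/2)\,\Omega_0+\sum_{0<a<1}\kappa_a(u)\,\Omega_a,\qquad
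\kappa_a(u)=\frac{e^{i(a-1/2)u}}{2\sin(u/2)} .
$$
This function is $L$-invariant and has poles only in $2\pi\mathbb{Z}$, with $r(u)=\Omega/u+O(1)$ near $0$.
For $0<a<1$ both the flip and the adjoint take $\Omega_a$ to $\Omega_{1-a}$. Hence
\begin{equation}\label{eqr}
r(u+2\pi)=t_1^{-1}r(u)t_1,\qquad r_{21}(-u)=-r(u),\qquad r(u)^*=r(\bar u),
\end{equation}
where $t_j=t^{(j)}$. Moreover $r(u)\to\mp\frac i2\Omega_0$ as $\im u\to\pm\infty$.

Let $\Hm$ be a Harish-Chandra module for $L_\CC$ and put $E(V)=(\Hm\otimes V)^L$ for $V\in\Cat$. By Frobenius reciprocity
this functor corresponds to $\X=\ind_L^K(\Hm)$. On the finite dimensional space $E(V_1\otimes\cdots\otimes V_n)$ we
consider the operators
$$
\Omega_{\pm j}=\sum_k\pi_\pm(X_k)X_k^{(j)},\qquad B_j=\tfrac i2(\Omega_{+j}-\Omega_{-j}).
$$

\begin{lemma}\label{flat}
The system $df=\hbar\big(\sum_jB_j\,du_j+\sum_{j<k}r_{jk}(u_j-u_k)\,d(u_j-u_k)\big)f$ with values in
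$E(V_1\otimes V_2\otimes V_3)$ is flat.
\end{lemma}

\begin{proof}
The form is closed, so by symmetry it suffices to show that the coefficients of $du_1$ and $du_2$ commute. Since $r$ is
$L$-invariant we have $[r_{12},B_1+B_2]=0$. The commutator is therefore $[B_1,B_2]+Y$, where
$$
Y=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]\in\fg^{\otimes3}.
$$
As a function of $u_1$, the residues of $Y$ vanish by invariance of $\Omega$ and \eqref{eqr}. Moreover $Y$ is bounded for
$\im u_1\to\pm\infty$, and the shift by $2\pi$ acts by $\Ad(t^{-1})$ in the first leg. By Liouville's theorem $Y$ is
constant in $u_1$, so its first leg lies in $\fl$. The same holds for the other legs, hence only $\Omega_0$ contributes.
Put $\varphi=\sum_{k,l}X_k\otimes X_l\otimes[X_k,X_l]$ and $\gamma_{jk}=\cot((u_j-u_k)/2)$. The addition formula for the
cotangent gives
$$
Y=\tfrac14(\gamma_{12}\gamma_{13}-\gamma_{12}\gamma_{23}+\gamma_{13}\gamma_{23})\,\varphi=-\tfrac14\varphi .
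$$
On the other hand $[B_1,B_2]=-\frac14\sum X_k^{(1)}X_l^{(2)}\pi([X_k,X_l])$, and on invariant vectors this equals
$$
\tfrac14\sum_{k,l}X_k^{(1)}X_l^{(2)}\big([X_k,X_l]^{(1)}+[X_k,X_l]^{(2)}+[X_k,X_l]^{(3)}\big).
$$
The first two terms cancel, because $\sum_kX_k[X_k,X]=\frac12\ad(C^L)X$ and $\ad(C^L)$ is symmetric. The third term is
$\frac14\varphi$.
\end{proof}

On $E(U\otimes V)$ consider the equation
\begin{equation}\label{eqkz}
f'(u)=\hbar A(u)f(u),\qquad A(u)=B_1+r(u).
\end{equation}
The eigenvalues of $\hbar\Omega$ are imaginary. So there is a unique fundamental solution
$\Psi(u)=\Gamma(u)u^{\hbar\Omega}$ with $\Gamma$ holomorphic and invertible for $|\re u|<2\pi$ and $\Gamma(0)=1$.
Since $A(u)=t_1^{-1}A(u-2\pi)t_1$, there is a constant invertible operator $S=S_{U,V}$ such that
\begin{equation}\label{eqS}
\Psi(u)=t_1^{-1}\,\Gamma(u-2\pi)\,(2\pi-u)^{\hbar\Omega}\,S
\end{equation}
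for $0<\re u<2\pi$. If $P_\epsilon$ denotes transport from $\epsilon$ to $2\pi-\epsilon$ along the real axis, then
\begin{equation}\label{eqlimit}
S=\lim_{\epsilon\to0}\ \epsilon^{-\hbar\Omega}\,t_1P_\epsilon\,\epsilon^{\hbar\Omega}.
\end{equation}
For $\hbar=0$ we get $S=t_1$. This is the representation of $G_1$ on $\ind_L^K(\Hm)$ in which $C(K)$ acts by restriction
to the conjugacy class of $t$.

\begin{prop}\label{functor}
The operators $S_{U,V}$ define the structure of an admissible $G_q$-module $F_x(\Hm)$ on $\ind_L^K(\Hm)$.
The functor $F_x$ is exact and faithful.
\end{prop}

\begin{proof}
The construction is natural in $U$, $V$ and $\Hm$. Exactness is clear, and faithfulness holds because every irreducible
representation of $L$ occurs in a representation of $K$. It remains to prove \eqref{eqhex}.

Put $u_3=0$ in Lemma \ref{flat}, and consider the gaps $g_{12}=u_1-u_2$, $g_{23}=u_2$ and $g_{31}=2\pi-u_1$.
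For small $\epsilon$ the conditions $\epsilon^2\le g_{jk}\le2\pi-\epsilon$ define a hexagon. It has three long sides
$g_{jk}=\epsilon^2$ and three short sides $g_{jk}=2\pi-\epsilon$. With respect to any $L$-invariant inner product on
$\Hm$, the connection form is skew-adjoint up to the constant terms $\hbar B_j\,du_j$. Hence transport along the sides
is uniformly bounded, and changing the form by $o(1)$ in $L^1$-norm changes the transport by $o(1)$.

On a short side the equation agrees with \eqref{eqassoc} up to $O(\epsilon)$ in $L^1$-norm, after rescaling, permuting
the legs and conjugating as in \eqref{eqr}. On a long side it agrees in the same sense with \eqref{eqkz}, with the two
nearby points merged. Consider the unitaries
$$
D_{jk}=\epsilon^{\hbar\Omega_{jk}}\,\epsilon^{\hbar(\Omega_{12}+\Omega_{13}+\Omega_{23})}.
$$
The second factor commutes with the associators, and by naturality $\Omega_{jk}$ commutes with the operator $S$ in
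which the legs $j,k$ are merged. Start at the vertex $g_{12}=\epsilon^2$, $g_{31}=2\pi-\epsilon$ and go along the short
side. Up to $o(1)$, the transports along five consecutive sides are
\begin{gather*}
D_{23}\Phi_{123}D_{12}^{-1},\qquad t_1^{-1}D_{23}S_{1,23}D_{23}^{-1},\qquad t_1^{-1}D_{31}\Phi_{231}D_{23}^{-1}t_1,\\
(t_1t_2)^{-1}D_{31}S_{2,31}D_{31}^{-1}t_1,\qquad (t_1t_2)^{-1}D_{12}\Phi_{312}D_{31}^{-1}t_1t_2 .
\end{gather*}
By flatness their composition is the transport along the sixth side from the same starting point, which is
$(t_1t_2)^{-1}D_{12}S_{12,3}D_{12}^{-1}+o(1)$. Cancelling the outer unitaries and letting $\epsilon\to0$ yields
\eqref{eqhex}.
\end{proof}

\begin{lemma}\label{hermitian}
The operators $S_{U,V}$ for $\Hm$ and $\Hm^h$ preserve the canonical sesquilinear pairing between
$(\Hm\otimes U\otimes V)^L$ and $(\Hm^h\otimes U\otimes V)^L$. In particular, if $\Hm$ is unitarisable then so is
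$F_x(\Hm)$.
\end{lemma}

\begin{proof}
The adjoint of $\Omega_{\pm1}$ is $\Omega_{\mp1}$. Together with \eqref{eqr} this shows that the operators $A(u)$ for
$\Hm$ and $\Hm^h$ are adjoint to each other for real $u$. Since $\hbar$ is imaginary, each factor in \eqref{eqlimit}
preserves the pairing.
\end{proof}

We next compare the functors for different points of the alcove. Let $\alc_x$ be the set of all $y\in\alc$ such that
$(\alpha,y)\in\mathbb{Z}$ implies $(\alpha,y)=(\alpha,x)$ for every root $\alpha$. This is an open neighbourhood of $x$
in $\alc$ which contains the interior of $\alc$. For $y\in\alc_x$ the group $L_y$ is the centraliser of $y-x$ in $L_x$.

\begin{prop}\label{induction}
Let $y\in\alc_x$ and $\eta=y-x$. For every Harish-Chandra module $\Hm'$ for $(L_y)_\CC$ we have
$F_x(\Ind(\Hm'))\cong F_y(\Hm'[\eta/\hbar])$.
\end{prop}

\begin{proof}
We show that $\ell$ intertwines the operators $S$. By \eqref{eqell} we have
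$\ell(\pi_+-\pi_-)(e_{\pm\alpha})=\mp\ell\pi(e_{\pm\alpha})$ for $\alpha\in R(\eta)$. On invariant vectors we may replace
$\pi(X)$ by $-X^{(1)}-X^{(2)}$. The resulting terms acting on the first leg alone add up to
$-\frac i2\sum_\alpha[e_\alpha,e_{-\alpha}]=-i\rho(\eta)$, which cancels the shift in \eqref{eqell}. Hence
\begin{equation}\label{eqB}
\ell B_1=\Big(B_1'-\tfrac i2\sum_{\alpha\in R(\eta)}(e_\alpha\otimes e_{-\alpha}-e_{-\alpha}\otimes e_\alpha)\Big)\ell,
\end{equation}
where $B_1'$ is associated with $\Hm'$. Note that $\frac12\cot(u/2)-\frac i2=\kappa_0(u)$ and
$\frac12\cot(u/2)+\frac i2=\kappa_1(u)$.

Let $f$ solve \eqref{eqkz} and put $g(u)=\exp(iu\eta)^{(1)}\ell f(u)$. Conjugation by $\exp(iu\eta)^{(1)}$ turns
$\kappa_a\,e_\alpha\otimes e_{-\alpha}$ into $\kappa_{a+(\alpha,\eta)}\,e_\alpha\otimes e_{-\alpha}$. Since
$y\in\alc_x$, the new index is the fractional part of $(\alpha,y)$ for each root $\alpha$ which is not a root of $L_y$.
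Therefore
$$
g'=\big(i\eta^{(1)}+\hbar B_1'+\hbar r^y(u)\big)g,
$$
where $r^y$ is the function attached to $y$. This is equation \eqref{eqkz} for $y$ and $\Hm'[\eta/\hbar]$.
As $t_y\exp(2\pi i\eta)=t_x$, the claim follows from \eqref{eqlimit}.
\end{proof}

\section{Submodules and central characters} \label{secsub}

In this section we establish the two properties of $F_x$ on which the classification rests. The first one is proved by
showing that a submodule for $G_q$ is automatically a submodule for $G_1$.

\begin{theorem}\label{submodules}
Let $\Hm$ be a real Harish-Chandra module for $L_\CC$. Then every submodule of $F_x(\Hm)$ equals $F_x(\Hm_0)$ for a
submodule $\Hm_0\subset\Hm$. The functor $F_x$ is fully faithful on real modules.
\end{theorem}

\begin{proof}
A submodule is a subfunctor $N\subset E$ preserved by the operators $S$. Fix $U$ and $V$ and put $Y=N(U\otimes V)$.
This space is invariant under $\Omega$ and $S$. We claim that it is invariant under $t_1$ and $B_1$ as well.

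We first estimate $\Psi$. On invariant vectors we have $\Omega_0=-\Omega_{+1}-\Omega_{-1}-(C^L)^{(1)}$, so that
$$
A(u)\to B_1\mp\tfrac i2\Omega_0=\pm i\big(\Omega_{\pm1}+\tfrac12(C^L)^{(1)}\big)\qquad\text{as }\im u\to\pm\infty .
$$
The operator in brackets is half the difference of the Casimir operators of $\pi_\pm\otimes U$ and $\pi_\pm$.
By a theorem of Kostant \cite{Kostant2}, the tensor product of $U$ with a module of infinitesimal character $\lambda$
has only generalised infinitesimal characters $\lambda+\nu$, with $\nu$ a weight of $U$. Since $\Hm$ is real, the operator
in brackets thus has real spectrum. Along vertical lines \eqref{eqkz} has coefficient $i\hbar A(u)$, whose limits
therefore have imaginary spectrum. Gronwall's inequality gives
\begin{equation}\label{eqgrowth}
\|\Psi(u)\|=O(e^{\epsilon|\im u|})\qquad\text{for every }\epsilon>0,
\end{equation}
uniformly for $0<\re u<2\pi$ and $|\im u|\ge1$.

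Let $m=\dim Y$ and let $w$ span the line $\Lambda^mY$ in $\Lambda^mE(U\otimes V)$. Put
$\beta=\mathrm{Tr}(\Omega|_Y)\in\RR$ and $d=\det(S|_Y)$. For $|\re u|<2\pi$ define
$$
v(u)=|d|^{-u/2\pi}\Big(\frac{u}{2\sin(u/2)}\Big)^{\hbar\beta}\Lambda^m\Gamma(u)\,w .
$$
For $0<\re u<2\pi$ we have $v(u)=|d|^{-u/2\pi}(2\sin(u/2))^{-\hbar\beta}\Lambda^m\Psi(u)\,w$, and \eqref{eqS} gives
\begin{equation}\label{eqperiodic}
v(u)=\frac{d}{|d|}\,\Lambda^m(t_1^{-1})\,v(u-2\pi).
\end{equation}
Hence $v$ extends to an entire function. The scalar factors in front of $\Lambda^m\Psi(u)w$ are bounded on the strip
because $\hbar\beta$ is imaginary, so $v$ satisfies \eqref{eqgrowth} as well. By \eqref{eqperiodic}, each coordinate of $v$
in an eigenbasis of $\Lambda^m(t_1)$ has an expansion $\sum_{n\in\mathbb{Z}}a_ne^{i(n+\theta)u}$ with $\theta\in\RR$.
Integrating along $\im u=y$ yields $|a_n|=O(e^{(n+\theta)y+\epsilon|y|})$ for $y\to\pm\infty$. So $a_n=0$ unless
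$n+\theta=0$, and $v$ is constant, equal to $w$.

Now \eqref{eqperiodic} shows $t_1Y=Y$. We also get $\Psi(u)Y=Y$ for all $u$, and hence $A(u)Y\subset Y$. The two limits of
$A(u)$ add up to $2B_1$, which proves the claim.

Next let $\phi\in\Hom_L(V,V')$. The equivariant map $ktk^{-1}\mapsto k\phi k^{-1}$ extends continuously to $K$.
Approximating by regular functions and averaging, we see that the values at $t$ of regular equivariant maps
$K\to\Hom(V,V')$ are dense in $\Hom_L(V,V')$, and hence exhaust it. So there are $U\in\Cat$ and
$\psi\in\Hom_K(U\otimes V,U\otimes V')$ with $\phi=(\mathrm{Tr}_U\otimes\id)(t_1\psi)$. This exhibits $\phi$ as a
composition of $K$-equivariant maps and the operator $t_1$ on $U\otimes\bar U\otimes V'$. It follows that $\phi$ maps $N(V)$
to $N(V')$. By semisimplicity we get $N(V)=(\Hm_0\otimes V)^L$ for an $L$-invariant subspace $\Hm_0\subset\Hm$.
Since $B_1$ preserves $N(U\otimes V)$ for all $V$, it preserves $\Hm_0\otimes U$. Choosing $U$ faithful shows that
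$\Hm_0$ is invariant under $\pi_+-\pi_-$, so it is a submodule.

Finally, the graph of a morphism $F_x(\Hm)\to F_x(\Hm')$ comes from a submodule of $\Hm\oplus\Hm'$. As $F_x$ is exact
and faithful, this submodule is again a graph.
\end{proof}

\begin{prop}\label{central}
If $\Hm$ has left infinitesimal character $\lambda\in\fh$, then $F_x(\Hm)$ has central character $t_xq^{2\lambda}$.
\end{prop}

\begin{proof}
By \eqref{eqzU} and Lemma \ref{rotation}, the operator $z_U$ acts on $E(V)$ by
\begin{equation}\label{eqloop}
\dim_q(U)\,(\xi_U^*\otimes\id)\,\Phi^{-1}\,q^{-C^{(1)}-\Omega}S_{U,\bar U\otimes V}\,\Phi\,(\xi_U\otimes\id).
\end{equation}

Assume first that $x=0$ and $\Hm=V_+\otimes V_-$, with $\pi_\pm$ acting on the finite dimensional irreducible
representation $V_\pm$. In the variable $z=e^{iu}$ equation \eqref{eqkz} reads
$$
\frac{df}{dz}=\hbar\Big(\frac{\Omega_{+1}+\frac12C^{(1)}}{z}+\frac{\Omega}{z-1}\Big)f .
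$$
We have $u\sim i(1-z)$ near $0$. So $\Psi=z^{\hbar C^{(1)}/2}\,\Psi_1(z)\,q^{\Omega/2}$ for $\im u>0$, where $\Psi_1$ is the
solution of \eqref{eqassoc} for $V_+\otimes U\otimes V$. Continuing \eqref{eqS} through the upper half plane gives
$\Psi(u+2\pi)=\Psi(u)q^{-\Omega}S$. Computing the same monodromy from $\Psi_1=\Psi_0\Phi^{-1}$ we obtain
$$
q^{-C^{(1)}-\Omega}S=q^{-\Omega/2}\;\Phi\,q^{2\Omega_{+1}}\Phi^{-1}\;q^{\Omega/2}.
$$
The middle factor is the double braiding of $V_+$ and $U$, acting on $V_+\otimes(U\otimes V)$. It commutes with the Casimir
operators of $U$ and $V$, so we may replace $q^{\Omega/2}$ by $q^{C_{U\otimes V}/4}$, which is a natural automorphism of
$E$. Hence $z_U$ is conjugate to the partial quantum trace of the double braiding. This is the scalar
$\chi_U(q^{2(\nu+\rho)})$, where $\nu$ is the highest weight of $V_+$, see section 3.3 in \cite{BK}. So the claim holds in
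this case.

Next let $x=0$ and $\Hm=I_K(\lambda,\mu)$, and identify $E(V)$ with $V_\mu$. By \eqref{eqB} the operator $B_1$ is affine
in $\lambda$. For fixed $U,V,\mu$, the difference of \eqref{eqloop} and $\chi_U(q^{2\lambda})$ is therefore a holomorphic
function of $(\hbar,\hbar\lambda)$, for $\hbar$ in a neighbourhood of $i\RR$. In particular, its Taylor coefficients at
$\hbar=0$ are polynomials in $\lambda$. If $\lambda$ is integral and sufficiently antidominant, then $I_K(\lambda,\mu)$
contains $V_+\otimes V_-$, where $V_+$ has lowest weight $\lambda+\rho$ and $V_-$ has highest weight $-\lambda-\mu-\rho$.
Moreover $\dim(V_+\otimes V_-\otimes V)^K=\dim V_\mu$ for such $\lambda$. By the first step the polynomials vanish on this
Zariski dense set, so they vanish identically.

For arbitrary $x$ choose $y$ in the interior of $\alc$, and define principal series for $L_x$ using $\eta=y-x$.
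Applying Proposition \ref{induction} twice we get
$$
F_x(I_L(\lambda,\mu))\cong F_y(\CC_{\lambda+(y-x)/\hbar,\,\mu})\cong F_0(I_K(\lambda-x/\hbar,\mu)).
$$
This module has central character $\exp(2\pi i(\hbar\lambda-x))=t_xq^{2\lambda}$.

The claim follows for $\Um_\lambda(V)$ with generic $\lambda$, and then for all $\lambda$ since \eqref{eqloop} depends
continuously on $\lambda$. Every module with left infinitesimal character $\lambda$ is a quotient of some
$\Um_\lambda(V)$.
\end{proof}

\section{The unitary dual} \label{secdual}

We now combine the results of the previous sections. The following theorem is the main result of the paper.

\begin{theorem}\label{main}
The assignment $(x,\Hm)\mapsto F_x(\Hm)$ is a bijection from pairs consisting of $x\in\alc$ and an isomorphism class of
simple real Harish-Chandra modules for $(L_x)_\CC$ onto the isomorphism classes of simple admissible $G_q$-modules.
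The module $F_x(\Hm)$ is unitarisable if and only if $\Hm$ is. In particular,
$$
\Irr(G_q)\cong\bigsqcup_{x\in\alc}\Irr_\RR((L_x)_\CC),
$$
and the $K_q$-types of the representation attached to $(x,\Hm)$ are those of $\ind_{L_x}^K(\Hm)$.
\end{theorem}

\begin{proof}
If $\Hm$ is simple and real then $F_x(\Hm)$ is simple by Theorem \ref{submodules}. By polar decomposition, every
$s\in T_\CC$ is $W$-conjugate to an element $t_xq^{2\lambda}$ with $\lambda\in\fh_\RR$ and a unique $x\in\alc$.
So Proposition \ref{central} shows that $F_x(\Hm)$ determines $x$. It then determines $\Hm$ because $F_x$ is fully
faithful.

Let $\X$ be a simple admissible $G_q$-module, and write its central character as $s=t_xq^{2\lambda}$ with
$\lambda\in\fh_\RR$. Choose $V$ with $(\X\otimes V)^K\neq0$, so that $\X$ is a quotient of $Q_s(V)$.
The module $\Um_\lambda(V)$ is real, and $F_x(\Um_\lambda(V))$ has central character $s$. By \eqref{eqQ}, the canonical
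element of $(\Um_\lambda(V)\otimes V)^L$ defines a morphism
$$
Q_s(V)\to F_x(\Um_\lambda(V)).
$$
According to Theorem \ref{submodules} its image is of the form $F_x(\Hm_0)$. The submodule $\Hm_0$ contains
$1\otimes\bar V$, so the morphism is surjective. By \eqref{eqQ} and \eqref{eqU} both sides have the same finite
multiplicities, so it is bijective. Using Theorem \ref{submodules} once more we conclude $\X\cong F_x(\Hm)$ for a quotient
$\Hm$ of $\Um_\lambda(V)$, which is necessarily simple.

If $\Hm$ is unitarisable then so is $F_x(\Hm)$ by Lemma \ref{hermitian}. Conversely, assume that $F_x(\Hm)$ has an inner
product for which all operators $S$ are unitary. By Lemma \ref{hermitian} this inner product defines an isomorphism of
$G_q$-modules $F_x(\Hm)\to F_x(\Hm^h)$. Both $\Hm$ and $\Hm^h$ are real, so it comes from a morphism $\Hm\to\Hm^h$, that
is, from an invariant sesquilinear form on $\Hm$. This form is positive definite on $(\Hm\otimes V)^L$ for all
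$V\in\Cat$, and hence on $\Hm$.
\end{proof}

We turn to the Fell topology. Let $p:\Irr(G_q)\to\alc$ be the map sending $F_x(\Hm)$ to $x$ for real $\Hm$.
Fix $x$, put $L=L_x$, and consider the closed Weyl chamber of $L$ which contains $\alc-x$. For $\Hm\in\Irr(L_\CC)$ with
left infinitesimal character $\lambda$, let $\eta(\Hm)$ be the conjugate of $-\re(\hbar\lambda)$ in this chamber.
The infinitesimal character is continuous on the unitary dual and $\alc_x-x$ is open in the chamber, so
$$
\mathbf{U}_x=\{\Hm\in\Irr(L_\CC)\mid x+\eta(\Hm)\in\alc_x\}
$$
is an open set.

\begin{theorem}\label{topology}
The map $p$ is continuous, and $F_x$ is a homeomorphism from $\mathbf{U}_x$ onto the open subset $p^{-1}(\alc_x)$ of
$\Irr(G_q)$. These subsets cover $\Irr(G_q)$ as $x$ runs through the vertices of $\alc$.
\end{theorem}

\begin{proof}
For multiplicity free $V\in\Cat$, the space $E(V)$ in any unitary representation of $G_q$ is the range of a projection in
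$C^*(K_q)$. Let $A_q(V)$ be the corresponding corner of the full group $C^*$-algebra of $G_q$. It is the closed span of
the operators $\phi'S_{U,V'}\phi$, where $\phi,\phi'$ are morphisms in $\Cat$. The spectra of these corners form an open
cover of $\Irr(G_q)$. The operators $z_U$ define central elements of each corner, so the central character is continuous,
and hence so is $p$. The last claim holds because $y\in\alc_x$ whenever $x$ is a vertex of the smallest face containing $y$.

By Vogan's reduction to real infinitesimal character, see Theorem 16.10 in \cite{Knapp}, every $\Hm\in\mathbf{U}_x$ has
the form $\Ind(\Hm'[-\eta/\hbar])$, where $\eta=\eta(\Hm)$, $y=x+\eta$ and $\Hm'\in\Irr_\RR((L_y)_\CC)$.
Proposition \ref{induction} gives $F_x(\Hm)\cong F_y(\Hm')$. Conversely, for any $y\in\alc_x$ and any such $\Hm'$ this
induced module is unitary, and it is simple because its image under $F_x$ is. So Theorem \ref{main} shows that
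$F_x:\mathbf{U}_x\to p^{-1}(\alc_x)$ is a bijection with $p(F_x(\Hm))=x+\eta(\Hm)$.

It suffices to show that this is a homeomorphism over each compact set $\Sigma\subset\alc_x$. Let $D$ be the quotient of
$C^*(L_\CC)$ whose spectrum consists of all $\Hm$ with $x+\eta(\Hm)\in\Sigma$. Let $D(V)$ be the corner of
$D\otimes\End(V)$ given by the projection onto $L$-invariant vectors. The positive Laplacian
$\Delta=\sum_k\big(\pi(X_k)^2-(\pi_+-\pi_-)(X_k)^2\big)$ acts on $\Hm$ by
$$
2\pi(C^L)-4\re(\lambda,\lambda)+4(\rho_L,\rho_L).
$$
As $\im\lambda$ is bounded on the spectrum of $D$, this is uniformly bounded on each $L$-type. The heat kernel and its
first derivatives are integrable, so $e^{-\Delta}$ and $\pi_\pm(X)e^{-\Delta}$ belong to $C^*(L_\CC)$. It follows that
$D(V)$ is unital and that $B_1\in D(U\otimes V)$. The limit \eqref{eqlimit} then converges in norm, and
$S_{U,V}\in D(U\otimes V)$.

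We thus obtain $*$-homomorphisms $A_q(V)\to D(V)$ which implement $F_x$. By the previous step, the irreducible
representations of $D(V)$ remain irreducible and pairwise inequivalent on the image. They are finite dimensional, so the
Stone-Weierstrass theorem for type I algebras, see 11.1.6 in \cite{Dixmier}, shows that $A_q(V)\to D(V)$ is surjective.
Hence the induced map on spectra is a homeomorphism onto its image. Letting $V$ increase finishes the proof.
\end{proof}

For $K=Sp(n)$ the centralisers have the form $Sp(a)\times Sp(b)\times U(n_1)\times\cdots\times U(n_k)$, so
Theorem \ref{main} and the results of Vogan \cite{Vogan} and Barbasch \cite{Barbasch} give an explicit list.
For $K=G_2$ they are $G_2$, $SU(3)$, $SO(4)$, $U(2)$ and $T$, and the list follows from \cite{Duflo2}. In every type,
unitarity of a given module can now be decided by the algorithm in \cite{ALTV}, and the answer does not depend on $q$.

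The central states on $K_q$ are the vector states of $K_q$-fixed vectors in unitary representations of $G_q$ \cite{DFY}.
Proposition \ref{central} and Theorem \ref{main} therefore show that the extremal ones are precisely the multipliers
$$
U\mapsto\frac{\chi_U(t_xq^{2\lambda})}{\dim_q(U)},
$$
where $x\in\alc$ and $\lambda\in\fh_\RR$ is the left infinitesimal character of an irreducible unitary spherical
representation of $(L_x)_\CC$.

In particular, the trivial representation of $(L_x)_\CC$ yields an irreducible unitary representation of $G_q$ on
$L^2(K/L_x)$. If $L_x$ is semisimple without factors of rank one, then $(L_x)_\CC$ has property (T), and
Theorem \ref{topology} shows that this representation is an isolated point of $\Irr(G_q)$. Examples are given by
$G_2/SU(3)$, by $F_4/Spin(9)$, and by the spheres $Spin(2n+1)/Spin(2n)$ for $n\ge3$.

\end{document}
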